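\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lf}{\operatorname{left}}
\newcommand{\rt}{\operatorname{right}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Low-Diameter Decomposition of Planar Digraphs\\ with Loss $O((\log\log n)^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A low-diameter decomposition of a directed graph deletes a random set of edges so that every strongly connected component has diameter at most $\Delta$. It has \emph{loss} $\beta$ if an edge of length $\ell$ is deleted with probability at most $\beta\ell/\Delta$. Undirected planar graphs have constant loss, by a theorem of Klein, Plotkin, and Rao [STOC 1993]. For planar digraphs, the best known loss was the $O(\log n\log\log n)$ that holds for all digraphs.

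We show that planar digraphs have loss $O((\log\log n)^2)$, an exponential improvement. This also gives $O((\log\log n)^2)$-approximations for symmetric multicut and subset feedback arc set in planar digraphs. The proof adapts the source-halving step of the network decomposition algorithm of Chang and Ghaffari [PODC 2021] to directed paths that cross a cluster, and combines it with a primal-dual algorithm on the dual graph.
\end{abstract}

\section{Introduction}
Low-diameter decomposition is a basic tool for divide and conquer on graphs. Its directed version underlies the near-linear time algorithm for shortest paths with negative weights~\cite{BNW22}. General graphs need logarithmic loss, even when undirected. In this paper we show that planar digraphs do not.

\subsection{Background: Definitions}
\paragraph{Digraphs} We consider an $n$-vertex digraph $G=(V,E)$ without loops, with lengths $\ell:E\to\mathbb{R}_{\ge0}$, and we assume $n\ge16$ in asymptotic bounds. We write $d(u,v)$ for the directed distance, and $d(S,v)$ and $d(v,S)$ for its minimum over a set $S$. Paths, walks, and cycles are directed unless stated otherwise. The words \emph{connected}, \emph{planar}, and \emph{treewidth} refer to the underlying undirected multigraph. The \emph{diameter} of a vertex set is the largest $d(u,v)$ between two of its vertices, measured in $G$. Given costs $c:E\to\mathbb{R}_{\ge0}$, the \emph{volume} of $G$ is $\vol(G)=\sum_e c(e)\ell(e)$.

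\paragraph{Directed Low-Diameter Decomposition} A set $F\subseteq E$ is \emph{$\Delta$-bounded} if every strong component of $G-F$ has diameter at most $\Delta$. A \emph{low-diameter decomposition} (LDD) with loss $\beta$ is a random $\Delta$-bounded set $F$ with $\Pr[e\in F]\le\beta\,\ell(e)/\Delta$ for every edge $e$.

\paragraph{Relation to Cut Problems} In \emph{symmetric multicut}, we are given costs and pairs $(s_i,t_i)$. We must delete a cheapest set of edges so that no pair lies in a common strong component. In \emph{subset feedback arc set}, we must destroy all cycles through a given set of edges. The second problem reduces to the first: subdivide each given edge, and pair the new vertex with the tail of the edge.

\subsection{State of the Art}
For undirected graphs the optimal loss is $\Theta(\log n)$~\cite{Bar96}. Klein, Plotkin, and Rao~\cite{KPR93} obtained constant loss for planar graphs and for graphs excluding a fixed minor. Conroy and Filtser~\cite{CF25} determined the dependence on the minor.

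For digraphs, loss $O(\log^2n)$ was obtained in~\cite{BGW20,BNW22}. Bringmann, Fischer, Haeupler, and Latypov~\cite{BFHL25} improved it to $O(\log n\log\log n)$, which matches Seymour's bound for feedback sets~\cite{Sey95}. Symmetric multicut with $k$ pairs has an $O(\log k\log\log k)$-approximation~\cite{ENSS98}.

Better bounds were known only for digraphs of small width. M\'emoli, Sidiropoulos, and Sridhar~\cite{MSS18} obtained $O(w\log n)$ for treewidth $w$. Salmasi, Sidiropoulos, and Sridhar~\cite{SSS19} obtained constant loss for treewidth two and for bounded pathwidth. For planar digraphs, Kawarabayashi and Sidiropoulos~\cite{KS21} obtained loss $O(\log^2n)$ for the stronger notion of a quasipartition. As an LDD, this is weaker than the general bound.

The closest work is that of An and Filtser~\cite{AF26}, who began a systematic study of LDDs in structured digraphs and obtained loss $O(w)$ for pathwidth $w$. They record that the general bound is still the best one for planar digraphs. They also point out that a logarithmic factor seems hard to avoid with separators, since every level of the recursion cuts edges anew.

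One special case was well understood. If all cycles are longer than $2\Delta$, then the $\Delta$-bounded sets are the feedback arc sets. In planar digraphs, constant loss then follows from the Lucchesi--Younger theorem~\cite{LY78}. The difficulty lies in digraphs that have both short and long cycles.

\subsection{Our Contribution}
We show that planar digraphs admit a loss far below the logarithmic barrier.

\begin{theorem}\label{thm:main}
For every $n$-vertex planar digraph and every $\Delta>0$, there is an LDD with loss $O((\log\log n)^2)$.
\end{theorem}

Theorem~\ref{thm:main} follows from its version with costs.

\begin{theorem}\label{thm:cost}
There is a randomized polynomial-time algorithm that, given an $n$-vertex planar digraph $G$ with lengths and costs and given $\Delta>0$, returns a $\Delta$-bounded set of expected cost $O((\log\log n)^2)\cdot\vol(G)/\Delta$.
\end{theorem}

Indeed, let $\mathcal{Q}$ be the set of vectors that dominate a convex combination of indicator vectors of $\Delta$-bounded sets. By Theorem~\ref{thm:cost}, no nonnegative cost vector separates $\beta\ell/\Delta$ from $\mathcal{Q}$, for a suitable $\beta=O((\log\log n)^2)$. Hence $\beta\ell/\Delta\in\mathcal{Q}$, which is Theorem~\ref{thm:main}.

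\begin{corollary}
Symmetric multicut and subset feedback arc set have randomized polynomial-time $O((\log\log n)^2)$-approximations in planar digraphs.
\end{corollary}
\begin{proof}
Minimize the volume over all lengths with $d(s_i,t_i)+d(t_i,s_i)\ge1$ for every $i$. This is a linear relaxation of symmetric multicut. Then apply Theorem~\ref{thm:cost} with $\Delta=1/3$.
\end{proof}

Table~\ref{tab} compares our bound with earlier ones. We do not reach constant loss, and we do not know whether it is possible. Unlike the undirected theorem, ours does not extend to all minor-free graphs, as an example at the end of the paper shows.

\begin{table}[ht]
\centering
\caption{Directed low-diameter decomposition}\label{tab}
\begin{tabular}{|l|l|l|}
\multicolumn{1}{l}{\bf Digraphs}&\multicolumn{1}{l}{\bf Loss}&\multicolumn{1}{l}{\bf Reference}\\\hline
General&$O(\log n\log\log n)$&\cite{BFHL25}\\\hline
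Treewidth $w$&$O(w\log n)$&\cite{MSS18}\\\hline
Treewidth $2$&$O(1)$&\cite{SSS19}\\\hline
Pathwidth $w$&$O(w)$&\cite{AF26}\\\hline
Planar&$O(\log^2n)$, as a quasipartition&\cite{KS21}\\\hline
Planar&$O((\log\log n)^2)$&Theorem~\ref{thm:main}\\\hline
\end{tabular}
\end{table}

\subsection{Our Method}
\paragraph{Recap on the Technique of Chang and Ghaffari~\cite{CG21}} To obtain clusters of small strong diameter, Chang and Ghaffari first compute clusters with a weaker guarantee and then repair each of them by growing balls. The repair step in their Lemma~3.1 grows a ball around a \emph{set} of sources. If there is a wide range of radii with many vertices on both sides, it cuts in that range and stops. Otherwise it continues with one half of the sources. Thus logarithmically many balls suffice, however many sources there are, and each ball is a chance to stop.

\paragraph{Our Decomposition} We also compute clusters first and repair them by halving a set of sources. There are three steps.

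\begin{itemize}
\item[(I)] We form clusters of diameter $O(\log\log n)$ so that no surviving cycle of length at most $1$ meets two clusters. We carve along Thorup's path separators~\cite{Tho04}, as in~\cite{KS21}, but cut only edges that are close to the ball in both directions. Such an edge is absorbed by the ball with comparable probability. With exponential radii~\cite{Bar96}, the $\log n$ levels of the recursion then cost only a factor $\log\log n$.

\item[(II)] The surviving cycles between clusters are now long. We cannot contract the clusters and apply the Lucchesi--Younger theorem, because the length of such a cycle may lie inside the clusters. So we repair each cluster, ensuring that the two ends of every surviving passage through it are very close. The sources are the boundary vertices of the cluster, and each vertex runs its own halving of them. It meets $O(\log n)$ balls and may stop at each one, so exponential radii again give a factor $\log\log n$.

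\item[(III)] We destroy the long cycles by computing an arborescence in the dual graph with the primal-dual method~\cite{Edm67,Ful74}. The danger is that many growing sets charge the edges of the same cluster. We therefore keep a cluster closed until at most two sets can ever charge it. By planarity, a typical set touches only a constant number of closed clusters. By (II), ignoring those loses little of its length.
\end{itemize}

Averaging over growing sets in a planar graph was used for feedback sets by Goemans and Williamson~\cite{GW98}, and for quasi-bipartite directed Steiner trees by Friggstad and Mousavi~\cite{FM23}. The new points in (III) are the rule for opening clusters and the use of (II) to pay for it.

\section{Clustering the Short Cycles}\label{sec:short}
We use the following form of the Lipton--Tarjan separator theorem~\cite{LT79}. A \emph{root path} of a rooted tree is the undirected path from the root to some vertex.

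\begin{lemma}[\cite{Tho04}]\label{lem:sep}
Given a connected planar graph with a rooted spanning tree and nonnegative vertex weights, one can find in polynomial time three root paths whose deletion leaves components of at most half the total weight each.
\end{lemma}

A vertex $u$ is \emph{$L$-near} a set $I$ if both $d(I,u)\le L$ and $d(u,I)\le L$.

\begin{lemma}\label{lem:interval}
A path of length at most $L$ can be split into consecutive intervals of diameter at most $4L$ so that every vertex of the graph is $L$-near at most two intervals.
\end{lemma}
\begin{proof}
Let each interval start at the first unused vertex $p$ and end at the last vertex $q$ of the path with $d(q,p)\le3L$. Suppose $x$ precedes $y$ in this interval. Then $d(x,y)\le L$, and $d(y,x)\le d(y,q)+d(q,p)+d(p,x)\le4L$.

Suppose $u$ is $L$-near the intervals $I_i$ and $I_j$, where $j\ge i+2$. Then some $y\in I_j$ reaches some $x\in I_i$ through $u$ within distance $2L$. So $y$ reaches the first vertex of $I_{i+1}$ within distance $3L$. This contradicts the choice of the last vertex of $I_{i+1}$.
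\end{proof}

For a connected vertex set $K$ in a plane digraph $G$, a vertex is \emph{inside} $K$ if it lies in a bounded face of $G[K]$. An \emph{excursion} of $K$ is a walk with both ends in $K$ that has at least one internal vertex, and whose internal vertices are all inside $K$.

\begin{theorem}\label{thm:short}
Let $G$ be a connected plane digraph on at most $n$ vertices, with all lengths at most $1$. One can sample a partition of $V$ into connected clusters of diameter $O(\log\log n)$, together with a set $F_1$ with $\Pr[e\in F_1]\le11\,\ell(e)$, such that in $G-F_1$:
\begin{itemize}
\item[(A)] every closed walk that meets two clusters has length more than $1$;
\item[(B)] every excursion of a cluster has length more than $1$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $k=36(\lfloor\log_2n\rfloor+1)$, $R=\ln(k+1)$, and $L=R+1$. We first fix a sequence of intervals deterministically. We then carve one random ball around each interval.

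\paragraph{The Intervals} Let $z$ be a vertex on the outer face and let $U_0=\{z\}$. For $i\ge1$, let $U_i$ consist of all $v$ with $d(U_{i-1},v)\le L$ or $d(v,U_{i-1})\le L$. The \emph{layers} $U_0$ and $U_i\setminus U_{i-1}$ partition $V$. If $d(u,v)\le L$, then $u$ and $v$ are in equal or consecutive layers.

We build a spanning tree rooted at $z$, layer by layer. The vertices of layer $i$ with $d(U_{i-1},v)\le L$ are attached by a shortest-path out-forest rooted at $U_{i-1}$. Each other vertex of the layer is attached to its successor in a shortest-path in-forest rooted at $U_{i-1}$. A root path then splits into \emph{segments}, at most two per layer, each of which is a directed path of length at most $L$.

Next we define \emph{pieces} recursively, starting with $V$. For a piece $C$, apply Lemma~\ref{lem:sep} to $G$ with unit weights on $C$ and zero weights elsewhere, and discard the root paths that miss $C$. The components of $C$ minus these root paths are the child pieces. Every vertex lies in at most $\lfloor\log_2n\rfloor+1$ pieces, and lies on one of the chosen root paths.

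A piece $C$ is a component of $G-\Sigma$, where $\Sigma$ is the union of the root paths of the proper ancestors of $C$. Since $\Sigma$ is closed under taking parents in the tree, each root path chosen for $C$ is contained in $\Sigma\cup C$.

Split every segment of every chosen root path by Lemma~\ref{lem:interval}. Order the resulting intervals so that a piece precedes its children and each root path is traversed starting from $z$.

\paragraph{One Iteration} Let $I$ be the next interval. Let $G^\circ$ be the subgraph of $G$ induced by the unclustered vertices, with distances $d^\circ$, and let $I^\circ$ be the unclustered part of $I$. If $I^\circ$ is empty, we do nothing. Otherwise, consider the subgraph of $G^\circ$ induced by
\[
\{v: d^\circ(I^\circ,v)\le t\ \text{ and }\ d^\circ(v,I^\circ)\le t\},
\]
and let $K(t)$ be the union of its connected components that meet $I^\circ$. Draw $\theta\in[0,R]$ with density $e^{-\theta}/(1-e^{-R})$. The connected components of $G[K(\theta)]$ become clusters. We add to $F_1$ every edge $(u,v)$ of $G^\circ$ with $u\in K(\theta+1)$ such that
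\begin{equation}\label{eq:cut}
d^\circ(I^\circ,u)\le\theta<d^\circ(I^\circ,v)\qquad\text{or}\qquad d^\circ(v,I^\circ)\le\theta<d^\circ(u,I^\circ).
\end{equation}

\paragraph{Correctness} Every vertex is eventually clustered, and each cluster has diameter at most $2R+4L$.

Consider a walk in $G^\circ$ of length at most $1$ that avoids $F_1$ and has both ends in $K(\theta)$. All of its vertices lie in $K(\theta+1)$, so none of its edges satisfies~\eqref{eq:cut}. By the first condition it never leaves the out-ball of radius $\theta$. By the second it never enters the in-ball from outside. Hence the walk lies in $K(\theta)$, and so in a single cluster.

For (A), apply this to the first iteration that clusters a vertex of the closed walk.

For (B), observe that after each iteration the clustered vertices form a connected set containing $z$. Indeed, the root path from $z$ through $I$ is then clustered, and every new cluster meets $I$. So when a cluster $K$ is created, all previously clustered vertices lie in the outer face of $G[K]$. An excursion of $K$ is therefore a walk in $G^\circ$. If it had length at most $1$, it would lie in $K$, a contradiction.

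\paragraph{Cut Probability} Fix an edge $e=(u,v)$. An iteration can cut $e$ only if $u\in K(L)$. In that case $u$ is $L$-near $I$, and $u$ belongs to the piece of $I$, because the set $\Sigma$ of that piece is already clustered. There are three root paths per piece, three relevant layers, two segments per layer, and two intervals per segment. So a fixed set of at most $k$ iterations can cut $e$.

Condition on the history before one of them, with $u$ unclustered, and let $a=\min\{t:u\in K(t)\}$. The edge is cut only if $\theta\ge a-1$ and $\theta$ lies in one of two fixed ranges of length $\ell(e)$. This has probability at most
\[
2\ell(e)\cdot\frac{e^{1-a}}{1-e^{-R}}\ \le\ 2e\,\ell(e)\Big(\Pr[\theta\ge a]+\frac1k\Big).
\]
If $\theta\ge a$, then $u$ is clustered, and this happens in at most one iteration. Summing over the iterations gives $\Pr[e\in F_1]\le4e\,\ell(e)\le11\,\ell(e)$.
\end{proof}

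\section{Shortening Passages via Source Halving}\label{sec:halving}
We begin with the halving lemma, which holds in every digraph.

\begin{lemma}\label{lem:halving}
Let $x_1,\dots,x_m$ be vertices of a digraph $J$, where $m\le n$, and let $\delta>0$. One can sample a set $F$ with $\Pr[e\in F]=O(\log\log n)\cdot\ell(e)/\delta$ such that, whenever $x_j$ reaches a vertex $v$ in $J-F$, there is an index $j'\ge j$ with $d_J(x_{j'},v)<\delta$.
\end{lemma}
\begin{proof}
Define
\[
h_j(v)=\min\Big\{2,\ \frac2\delta\,d_J(\{x_j,\dots,x_m\},v)\Big\}-1\in[-1,1].
\]
This is nondecreasing in $j$. Fix a balanced binary search tree on $\{1,\dots,m\}$ with $k=\lceil\log_2(m+1)\rceil$ levels, and put $\lambda=\ln(k+1)$. For each index $j$, independently draw $\rho_j\in(0,1)$ with density $\lambda e^{-\lambda\rho}/(1-e^{-\lambda})$.

\paragraph{Algorithm} Each vertex $v$ walks down the search tree. At node $j$, it goes left if $h_j(v)>\rho_j$, goes right if $h_j(v)<-\rho_j$, and stops otherwise. Its \emph{label} is $j$ if it stops at $j$. If it leaves the tree in the gap between $j$ and $j+1$, where $0\le j\le m$, its label is $j+\frac12$. The set $F$ consists of the edges along which the label decreases.

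\paragraph{Correctness} The vertex $x_j$ goes right at every node $i\le j$ that it visits, since $h_i(x_j)=-1$. So its label exceeds $j$. A vertex $v$ with $h_j(v)=1$ goes left at every node $i\ge j$ that it visits, so its label is below $j$. Hence $x_j$ reaches $v$ in $J-F$ only if $h_j(v)<1$, as required.

\paragraph{Cut Probability} Fix $e=(u,v)$ and put $\eta=2\ell(e)/\delta$, so that $h_j(v)\le h_j(u)+\eta$ for all $j$. We may assume $\lambda\eta\le1$, as otherwise the bound is trivial.

If $e\in F$, consider the first node $j$ at which $u$ and $v$ act differently. There, either $h_j(u)<-\rho_j\le h_j(v)$ or $h_j(u)\le\rho_j<h_j(v)$. In both cases $|\rho_j-a|\le\eta$, where $a=|h_j(u)|$. Whether $u$ visits $j$ is independent of $\rho_j$, and
\[
\Pr[\,|\rho_j-a|\le\eta\,]\ \le\ 2e\lambda\eta\cdot\frac{e^{-\lambda a}}{1-e^{-\lambda}}\ =\ 2e\lambda\eta\Big(\Pr[\rho_j\ge a]+\frac1k\Big).
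\]
The event $\rho_j\ge a$ means that $u$ stops at $j$. The vertex $u$ visits at most $k$ nodes and stops at most once, so $\Pr[e\in F]\le4e\lambda\eta$.
\end{proof}

The lemma only says that \emph{some} source is close to $v$. On a face, the standard argument with crossing paths identifies the source.

\begin{lemma}\label{lem:face}
Let $J$ be a plane digraph on at most $n$ vertices, let $x_1,\dots,x_m$ be vertices that appear in this order around the outer face of a connected plane supergraph of $J$, and let $\varepsilon>0$. One can sample a set $F$ with $\Pr[e\in F]=O(\log\log n)\cdot\ell(e)/\varepsilon$ such that $d_J(x_i,x_j)\le\varepsilon$ whenever $x_i$ reaches $x_j$ in $J-F$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:halving} four times with $\delta=\varepsilon/2$: to $J$ and to its reverse, each with the given order and with the opposite order. Let $F$ be the union of the four sets.

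Suppose $x_i$ reaches $x_j$ in $J-F$. By symmetry, assume $i<j$. The application to $J$ with the opposite order gives a path $P$ of length less than $\delta$ from some $x_{i'}$ with $i'\le i$ to $x_j$. The application to the reverse of $J$ with the given order gives a path $P'$ of length less than $\delta$ from $x_i$ to some $x_{j'}$ with $j'\ge j$. Since $i'\le i<j\le j'$, the two paths share a vertex. Following $P'$ to that vertex and then following $P$ gives $d_J(x_i,x_j)\le2\delta$.
\end{proof}

We now apply Lemma~\ref{lem:face} to each cluster. The length of a walk \emph{outside} a family of vertex sets is the total length of those edges of the walk that do not lie within one of the sets.

\begin{theorem}\label{thm:islands}
Given the clusters and the set $F_1$ of Theorem~\ref{thm:short}, one can sample a set $F_2$ with $\Pr[e\in F_2]=O(\log\log n)\cdot\ell(e)$ that has the following property. Let $H=G-F_1-F_2$, and call the strong components of the graphs $H[K]$, over all clusters $K$, \emph{islands}. Then every closed walk of $H$ that meets two islands has length at least $1/2$ outside any family of at most $12$ islands.
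\end{theorem}
\begin{proof}
Let $G_1=G-F_1$. For each cluster $K$, call the vertices on the outer face of $G[K]$ its \emph{boundary vertices}. Apply Lemma~\ref{lem:face} to $G_1[K]$ and its boundary vertices with $\varepsilon=1/24$. Let $F_2$ be the union of the resulting sets.

Fix a closed walk $W$ of $H$ that meets two islands, and a family $\mathcal{S}$ of at most $12$ islands. Then $W$ meets two clusters. The relation ``$K'$ lies inside $K$'' is a strict partial order on the clusters. We choose a subwalk $P$ of $W$ as follows.
\begin{itemize}
\item[(i)] Suppose some cluster visited by $W$ has another visited cluster inside it. Take a minimal such cluster $K$. Then $W$ contains an excursion of $K$. Write it as an edge $f$, followed by a walk $P$, followed by an edge $f'$.
\item[(ii)] Otherwise, write $W$ as an edge $f$ between two clusters, followed by a walk $P$ from the head of $f$ to its tail.
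\end{itemize}
In both cases, no vertex of $W$ is inside a cluster visited by $P$. Call a maximal subwalk of $P$ within one cluster a \emph{passage}. Each passage is entered and left by edges in the outer face of its cluster, so both of its ends are boundary vertices.

We now modify $P$. For each island $S\in\mathcal{S}$ in turn, replace the part of $P$ between its first and last visits to $S$ by a path within $S$. This does not increase the length outside $\mathcal{S}$ and adds no edge between clusters. So the passages still lie in $H$ and still have boundary vertices as their ends. Now at most $12$ passages meet $\mathcal{S}$. By Lemma~\ref{lem:face}, we can replace each of them by a path of length at most $\varepsilon$ in $G_1$ within the same cluster.

In case (i), the new walk together with $f$ and $f'$ is an excursion of $K$ in $G_1$. In case (ii), the new walk together with $f$ is a closed walk of $G_1$ that meets two clusters. By (B) or (A), its total length exceeds $1$. Hence $W$ has length at least $1-12\varepsilon=1/2$ outside $\mathcal{S}$.
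\end{proof}

\section{Cutting the Long Cycles}\label{sec:long}
Call an edge between two different islands a \emph{crossing edge}. It remains to destroy the cycles that contain one. We first treat the case in which no island separates crossing edges in the plane.

\begin{lemma}\label{lem:pd}
Let $H$ be a connected plane digraph whose vertices are partitioned into strongly connected islands. Suppose that:
\begin{itemize}
\item[(a)] for each island $S$, all crossing edges lie in a single face of $H[S]$;
\item[(b)] every closed walk that contains a crossing edge has length at least $1/2$ outside any family of at most $11$ islands.
\end{itemize}
For any costs, one can compute in polynomial time a set $F$ of cost at most $16\vol(H)$ such that no cycle of $H-F$ contains a crossing edge.
\end{lemma}
\begin{proof}
We may assume that there is a crossing edge. We restate the task in the dual graph, describe the algorithm, and then bound its cost.

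\paragraph{The Dual Problem} Let $\lf(e)$ and $\rt(e)$ be the faces on the two sides of an edge $e$. The edge gives two dual arcs: a \emph{paid} arc from $\lf(e)$ to $\rt(e)$ of cost $c(e)$, and a \emph{free} arc in the opposite direction of cost $0$. A face is a \emph{terminal} if it has a crossing edge on its boundary. Every other face is bounded by edges of a single island.

The duals of the crossing edges connect all terminals. Otherwise, a minimal dual cut between two terminals that avoids these edges would correspond to an undirected cycle within one island. This cycle would have crossing edges on both sides, contrary to (a).

Fix a terminal $o$. We will find a set $F'$ of cost at most $8\vol(H)$ such that $o$ reaches every terminal using free arcs and the paid arcs of $F'$. Reflecting the drawing reverses all dual arcs. So the same algorithm also gives a set $F''$ with which every terminal reaches $o$.

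The set $F=F'\cup F''$ then proves the lemma. Indeed, let $C$ be a cycle through a crossing edge $e$. There is a dual path from $\lf(e)$ to $\rt(e)$ that uses only free arcs and paid arcs of $F$. It passes from the left side of $C$ to the right side, so it uses the paid arc of an edge of $C$. That edge is in $F$.

\paragraph{Gadgets and Links} A \emph{gadget} is either an island or a single crossing edge, so every edge belongs to exactly one gadget. The \emph{nodes} of a gadget $A$ are the faces incident with its edges. For nodes $u$ and $v$, let $D_A(u,v)\in[0,\infty]$ be the least cost of a dual path from $u$ to $v$ that crosses only edges of $A$. For distinct terminal nodes $s$ and $t$ of $A$, we have a \emph{link} from $s$ to $t$ of cost $D_A(s,t)$.

A gadget is either \emph{open} or \emph{closed}. Initially the crossing edges are open and the islands are closed. An open gadget stays open. The algorithm raises numbers $y(X)$, initially zero, for sets $X$ of terminals. Let $y_A(X)$ be the part of $y(X)$ that has accumulated since $A$ was opened. For an open gadget $A$ and terminal nodes $s$ and $t$ of $A$, put
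\[
\varphi_A(t)=\sum_{X\ni t}y_A(X),\qquad w_A(s,t)=\sum_{X\ni t,\ X\not\ni s}y_A(X).
\]
We maintain $w_A(s,t)\le D_A(s,t)$. A link of an open gadget is \emph{tight} if equality holds.

\paragraph{Algorithm} Consider the digraph of tight links on the terminals. A strong component of it is \emph{active} if it does not contain $o$ and no tight link enters it. Let $X_1,\dots,X_a$ be the active sets, in a fixed order, and put $X_0=\{o\}$. We call $X_0,\dots,X_a$ the \emph{seeds}. Every terminal is reachable from some seed. The \emph{territory} of $X_i$ consists of the terminals for which $X_i$ is the first such seed. It contains $X_i$.

A set of terminals \emph{touches} an island if one of its faces is incident with a vertex of the island. We repeat the following steps until no set is active.
\begin{enumerate}
\item While some closed island is touched by at most two territories, open it, and recompute the tight links, the active sets, and the territories.
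\item Raise $y(X)$ at unit rate for all active sets $X$ simultaneously, until a new link becomes tight.
\end{enumerate}
Tight links stay tight, since they enter no active set. Every active set is entered by a link of a crossing edge, so Step~2 ends. There are polynomially many links, so the process ends in polynomial time.

Each set with $y(X)>0$ remains strongly connected by tight links. It follows that these sets form a laminar family, and that each of them lies within a single territory at all later times.

At the end, $o$ reaches every terminal by tight links. There is a spanning arborescence of tight links, rooted at $o$, that enters each set of the laminar family exactly once. To find it, contract the maximal sets, choose an arborescence, and recurse inside each set from its entry vertex. The total cost of its links is at most $\sum_Xy(X)$. Let $F'$ consist of the edges whose paid arcs lie on the dual paths of these links. It remains to show that $\sum_Xy(X)\le8\vol(H)$.

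\paragraph{Few Closed Islands} Fix a moment in Step~2. We claim that at least half of the $a$ active sets touch at most $11$ closed islands.

For every tight link with both ends in one territory, draw a cheapest dual path that realizes it. Each territory is then connected, since every terminal in it is reached from its seed within the territory.

We show that the drawings of different territories are disjoint. Suppose that paths from $s$ to $t$ and from $s'$ to $t'$, in different territories, share a face. We allow $s'=t'$, to cover the case that the shared face is a terminal. A face that is not a terminal is a node of only one gadget. So we may assume that both paths belong to the same open gadget $A$. No set with positive $y$ meets both territories, so $w_A(s,t')=\varphi_A(t')$ and $w_A(s',t)=\varphi_A(t)$. Exchanging the two paths at the shared face gives
\[
\varphi_A(t)+\varphi_A(t')\ \ge\ D_A(s,t)+D_A(s',t')\ \ge\ D_A(s,t')+D_A(s',t)\ \ge\ \varphi_A(t')+\varphi_A(t).
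\]
Thus the links from $s$ to $t'$ and from $s'$ to $t$ are both tight. Each of the two seeds then reaches a terminal in the territory of the other. This is impossible for the earlier seed.

The drawings cross only edges of open gadgets, and each closed island is connected. Therefore the bipartite graph that records which territories touch which closed islands is planar. Suppose there are $q\ge1$ closed islands and this graph has $I$ edges. By Step~1, $I\ge3q$. By Euler's formula, $I\le2(a+1+q)-4$. Hence $I<6a$, and the claim follows.

\paragraph{Swept Edges} For a set $X$ of terminals and a node $v$ of an open gadget $A$, define
\[
r_A^X(v)=\max\{\varphi_A(t)-D_A(v,t):\ t\in X\text{ is a node of }A\},
\]
where the maximum of the empty set is $-\infty$. The two dual arcs of an edge $e$ of $A$ give
\begin{equation}\label{eq:r}
r_A^X(\rt(e))-c(e)\ \le\ r_A^X(\lf(e))\ \le\ r_A^X(\rt(e)).
\end{equation}
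An active set $X$ \emph{sweeps} $e$ if $r_A^X(\lf(e))<0\le r_A^X(\rt(e))$.

We claim that if an active set $X$ touches at most $11$ closed islands, then it sweeps edges of total length at least $1/2$.

For a terminal node $s$ of an open gadget $A$, we have $r_A^X(s)\ge0$ if and only if $s\in X$. This is clear for $s\in X$. For $s\notin X$ and a node $t\in X$, the link from $s$ to $t$ is not tight, so $D_A(s,t)>w_A(s,t)=\varphi_A(t)$.

Let $M$ consist of $X$ and of all nodes $v$ of open gadgets $A$ with $r_A^X(v)\ge0$. Take the edges with exactly one side in $M$, and orient each so that $M$ is on its right. At every vertex, the in-degree then equals the out-degree. By~\eqref{eq:r}, those edges that belong to open gadgets are exactly the swept edges, with their original orientation. So, after the closed islands are contracted, every swept edge lies on a cycle of swept edges.

Some crossing edge is swept, because $o\notin X$ and the crossing edges connect the terminals. Take a cycle of swept edges through it. This cycle enters each closed island on it by a crossing edge whose right face is in $X$, so $X$ touches that island. Since islands are strongly connected, the cycle extends to a closed walk of $H$. Assumption (b) now proves the claim.

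\paragraph{Cost} We show that each edge $e$ is swept for a total time of at most $2c(e)$, summed over all active sets.

Let $A$ be the gadget of $e$. We first find two terminals such that every set that ever sweeps $e$ contains one of them. If $A$ is a crossing edge, take its two faces. If $A$ is an island, take one terminal from the seed of each of the at most two territories that touched $A$ when it was opened. This choice works because a set that sweeps $e$ contains a terminal node of $A$, and an active set contains every terminal that reaches it by tight links.

Fix one of the two terminals, and let $X(\tau)$ be its strong component at time $\tau$. The value $r_A^{X(\tau)}(\rt(e))$ never decreases. When it is finite and $X(\tau)$ is active, it increases at unit rate. By~\eqref{eq:r}, it lies in $[0,c(e))$ whenever $X(\tau)$ sweeps $e$. So $X(\tau)$ sweeps $e$ for a total time of at most $c(e)$.

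By the two claims, at every moment the active sets sweep a total length of at least $a/4$. Integrating over time,
\[
\sum_Xy(X)=\int a(\tau)\,d\tau\ \le\ 4\sum_e\ell(e)\cdot2c(e)=8\vol(H).\qedhere
\]
\end{proof}

We next remove assumption (a).

\begin{theorem}\label{thm:long}
Let $H$ and its islands be as in Theorem~\ref{thm:islands}. For any costs, one can compute in polynomial time a set $F_3$ of cost at most $16\vol(H)$ such that no cycle of $H-F_3$ contains a crossing edge.
\end{theorem}
\begin{proof}
We may assume that $H$ is connected. Contract all islands, and root the block tree of the resulting undirected multigraph at an arbitrary island. For a block $B$, let $S_B$ be its island closest to the root. Let $H_B$ consist of the islands and crossing edges of $B$, with $S_B$ contracted to a single vertex.

Deleting one island leaves $B$ connected, so $H_B$ satisfies (a). A closed walk of $H_B$ extends to a closed walk of $H$ by adding edges of $S_B$. So $H_B$ satisfies (b), with $S_B$ as the twelfth island. Let $F_3$ be the union of the sets that Lemma~\ref{lem:pd} gives for the graphs $H_B$. These graphs are edge-disjoint, so $F_3$ costs at most $16\vol(H)$.

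Suppose a cycle $C$ of $H-F_3$ contains a crossing edge. Among the blocks in which $C$ has a crossing edge, let $B$ be farthest from the root. Follow $C$ in both directions from such an edge until it closes up or reaches $S_B$. It enters no child block of $B$, so we obtain a cycle of $H_B-F_3$ that contains a crossing edge. This is a contradiction.
\end{proof}

Combining the three steps gives the main result.

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Let $\Lambda=O(\log\log n)$ be the diameter bound of Theorem~\ref{thm:short}. Multiply all lengths by $\Lambda/\Delta$, and let $\vol'=\Lambda\vol(G)/\Delta$ be the new volume. Delete all edges whose new length exceeds $1$. This costs at most $\vol'$.

In each remaining connected component, delete the sets $F_1$, $F_2$, and $F_3$ of Theorems~\ref{thm:short}, \ref{thm:islands}, and~\ref{thm:long}. Every strong component of what is left lies within an island, and hence within a cluster. So its diameter in the original lengths is at most $\Delta$. The expected total cost is
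\[
O(\log\log n)\cdot\vol'=O((\log\log n)^2)\cdot\vol(G)/\Delta.\qedhere
\]
\end{proof}

\subsection*{Barriers beyond Planar Digraphs}
One factor $\log\log n$ in our bound comes from the cluster diameter in Section~\ref{sec:short}, and the other from the halving in Section~\ref{sec:halving}. We do not know whether either is necessary. Planarity, however, cannot be replaced by an excluded minor: there are digraphs of treewidth at most $4$ for which every LDD has loss $\Omega(\log n/\log\log n)$.

\paragraph{Construction} Fix $N\ge2$. The digraph $G_0$ is a single \emph{leaf} edge $(a,b)$ of length $1/N$. To form $G_i$, take $N$ copies of $G_{i-1}$, called its \emph{children}, with ends $(a_j,b_j)$ for $j\in\mathbb{Z}_N$. Add new ends $a$ and $b$, and add the edges $(a,a_j)$, $(b_j,b)$, and $(b_j,a_{j+1})$ of length $0$.

With each child replaced by an edge and with an edge $ab$ added, this is a subgraph of a cycle with two apex vertices, and so has treewidth at most $4$. Gluing along edges preserves this bound. The digraph $G_N$ has $n\le4N^N$ vertices.

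\paragraph{Analysis} Take a cycle, and the smallest copy that contains it. The cycle avoids the two ends of this copy and passes through all $N$ of its children. So its length is at least $1$. For $\Delta=1/3$, an LDD must therefore destroy every cycle, and it can delete only leaf edges.

Call a copy \emph{blocked} if no path from its $a$ to its $b$ survives within it. Every copy other than a leaf has a blocked child, since otherwise a cycle survives. All children of a blocked copy are blocked. Hence at most $(N-1)^N$ of the $N^N$ leaves survive, and some leaf is deleted with probability at least $1-1/e$. This gives $3\beta/N\ge1-1/e$, that is, $\beta=\Omega(\log n/\log\log n)$.

\end{document}
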